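\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{Bprob}{Borsuk's Problem}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{rmk}{Remark}

\newcommand{\wt}{\widetilde}
\newcommand{\geps}{\varepsilon}
\newcommand{\gs}{\sigma}
\newcommand{\gt}{\tau}
\newcommand{\gD}{\Delta}
\newcommand{\gO}{\Omega}
\newcommand{\gS}{\Sigma}
\newcommand{\OL}{{OL}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\embdim}{\operatorname{embdim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}

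\begin{document}

\title{The embedding dimension of absolute retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The \emph{embedding dimension} of a compact metric space is the least dimension of a Euclidean space which contains a copy of it.
For an $n$-dimensional space it is at most $2n+1$.
Borsuk asked whether it is at most $2n$ when the space is an absolute retract.
We show that the answer is negative for every $n\ge 2$.
The examples are compactified mapping telescopes, built from octahedralizations of flag complexes.
They admit maps to $\rr^{2n}$ with arbitrarily small fibers.
\smallskip

\noindent \textbf{AMS classification numbers}.
Primary: 54C55, 57N35.
Secondary: 54C25, 57Q35.
\end{abstract}

\section*{Introduction}

A \emph{compactum} is a compact metric space.
The \emph{embedding dimension} of a compactum $X$, written $\embdim X$, is the least $m$ such that $X$ is homeomorphic to a subset of $\rr^m$.
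A compactum is an \emph{absolute retract} (abbreviated AR) if it is a retract of every compactum which contains it.
For finite dimensional compacta this is equivalent to being contractible and locally contractible \cite[Chapter V]{borsuk}.

By the Menger--N\"obeling Theorem,
\[
	\embdim X\le 2\dim X+1.
\]
Van Kampen \cite{vk} found finite complexes of every dimension for which equality holds.
His complexes have nonzero homology in the top degree, and one expects to save a dimension when $X$ is contractible.
Indeed, every $1$-dimensional AR is planar, and every contractible finite complex of dimension $n\ge 3$ embeds in $\rr^{2n}$ (see \cite{m09}).
This suggests the following question (see \cite{ms}).

\begin{Bprob}
	Does every $n$-dimensional AR embed in $\rr^{2n}$?
\end{Bprob}

The basic tool for such questions is the \emph{deleted product}
\[
	\wt X:=\{(x,y)\in X\times X\mid x\ne y\},
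\]
on which $t(x,y)=(y,x)$ is a free involution.
An embedding $e:X\to\rr^m$ determines a \emph{Gauss map} $\wt X\to S^{m-1}$, sending $(x,y)$ to the direction of $e(x)-e(y)$.
The Gauss map is equivariant with respect to $t$ and the antipodal map.
The first obstruction to the existence of an equivariant map is the \emph{van Kampen obstruction}, a cohomology class of $\wt X/t$ of degree $m$ and of order at most $2$.
Its mod $2$ reduction is $w^m$, where $w$ is the first Stiefel--Whitney class of the double cover $\wt X\to \wt X/t$.

The closest earlier work on Borsuk's Problem is that of Melikhov and Shchepin \cite{ms}.
For $n>3$ they prove that the van Kampen obstruction decides whether an $n$-dimensional compactum embeds in $\rr^{2n}$, and they deduce a positive answer under an additional hypothesis on local cohomology.
Say that $X$ \emph{quasi-embeds} in $\rr^m$ if for each $\delta>0$ there is a map $X\to \rr^m$ whose fibers have diameter $<\delta$.
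For each $n>1$ they construct an $n$-dimensional absolute \emph{neighborhood} retract (ANR) which quasi-embeds in $\rr^{2n}$ but does not embed there.
They also construct an $n$-dimensional AR which has no embedding in $\rr^{2n}$ of a special kind, called ``movable.''
As they point out, these examples do not settle the problem.
To our knowledge it has remained open for every $n\ge 2$.

We approach it through van Kampen's complexes, and obtain further examples from the calculation, by Avramidi, Davis, Okun and Schreve \cite{ados}, of the van Kampen obstruction of the \emph{octahedralization} $\OL$ of a $k$-dimensional flag complex $L$.
Their idea is that doubling a mod $2$ cycle of $L$ over one of its $k$-simplices produces a cycle of pairs of disjoint simplices on which $w^{2k}$ is nonzero.
They also exploit the fact that an obstruction of order $2$ is insensitive to odd torsion.
We lift their cycle to the integers.
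Then we enlarge the space so that the cycle, after a change which is invisible modulo $2$, gives a class divisible by every power of $3$.

In Section~\ref{s:prelim} we associate to each finite $k$-dimensional simplicial complex $Y$, with $k\ge1$, a $(k+1)$-dimensional AR, denoted $X(Y)$.
It is the one-point compactification of a locally finite CW complex.

\begin{mainthm}
	Suppose $L$ is a finite flag complex of dimension $k\ge1$.
	Put $n=k+1$, and let $X$ be the $n$-dimensional absolute retract $X(\OL)$.
	\begin{enumerate}[\upshape(1)]
		\item If $H_k(L;\zz)\ne0$, then $X$ does not embed in $\rr^{2n}$.
		More generally, for each $r\ge0$, the product $X\times[-1,1]^r$ does not embed in any topological manifold of dimension $2n+r$.
		\item For every $L$, the space $X$ quasi-embeds in $\rr^{2n}$.
	\end{enumerate}
\end{mainthm}

Taking $L$ to be a flag triangulation of $S^k$, we get the answer to Borsuk's Problem.

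\begin{cor}
	For each $n\ge2$ there is an $n$-dimensional AR of embedding dimension $2n+1$.
\end{cor}

\begin{rmk}
	We take from \cite{ms} the principle that an obstruction to embedding an ANR can vanish at every finite stage and still survive in the limit.
	The use of compactified mapping telescopes as examples also comes from earlier work, see \cite{ms} and \cite{mz}.
	In \cite{mz} Melikhov and Zaj\k{a}c obtain a $2$-dimensional AR which does not embed in a product of two $1$-dimensional ARs.
	The new ingredient here is the choice of the map from which the telescope is built.
\end{rmk}

The proof of (1) exhibits a class $\xi\in H_{2n-1}(\wt X;\zz)$ with two properties.
The first is that any equivariant map to $S^{2n-1}$ has odd degree on $\xi$.
The second is that $\xi$ is divisible by every power of $3$, so that any map to $S^{2n-1}$ has degree $0$ on it.
Hence, there is no Gauss map.
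The smallest case of the construction is described in Example~\ref{ex:k33}.

In $X$ the obstruction is concentrated at one point.
It can also be spread over the whole space.

\begin{cor}[cf.~Theorem~\ref{t:nowhere}]
	For each $n\ge2$ there is an $n$-dimensional AR in which no nonempty open subset embeds in $\rr^{2n}$.
\end{cor}

Homology has integer coefficients unless others are indicated.

\numberwithin{equation}{section}

\section{Octahedralization and telescopes}\label{s:prelim}

\paragraph{The octahedralization of a flag complex}
A simplicial complex $L$ is \emph{flag} if every set of pairwise adjacent vertices spans a simplex.
The complex $\OL$ has two vertices, $v^+$ and $v^-$, for each vertex $v$ of $L$.
Its simplices are obtained from those of $L$ by choosing a sign at each vertex.
Forgetting the signs is a simplicial map $p:\OL\to L$.

\paragraph{The compactified telescope of a map}
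Let $W$ be a finite CW complex of dimension $k$ and let $f:W\to W$ be a cellular map.
The \emph{telescope} of $f$ is
\[
	T:=\bigl(W\times[0,1]\times\{0,1,2,\dots\}\bigr)\big/\,(x,1,i)\sim(f(x),0,i+1).
\]
It is a countable, locally finite CW complex of dimension $k+1$.
Each of its points can be written uniquely as $[x,u,i]$ with $0\le u<1$.
The one-point compactification $X_f:=T\cup\{\infty\}$ is metrizable.

We use three continuous maps.
The \emph{height} $h:X_f\to[0,\infty]$ is given by $h[x,u,i]=i+u$ and $h(\infty)=\infty$.
The sets $X_{\ge j}:=h^{-1}[j,\infty]$ form a base of neighborhoods of $\infty$.
The \emph{shift} $\theta:X_f\to X_f$ fixes $\infty$ and sends $[x,u,i]$ to $[x,u,i+1]$.
Its iterate $\theta^j$ is a homeomorphism from $X_f$ onto $X_{\ge j}$.
The \emph{flow} $\varphi_s:X_f\to X_f$, for $s\in[0,\infty]$, is given by
\[
	\varphi_s[x,u,i]=[f^j(x),\,u+s-j,\,i+j],\qquad\text{where } j=\lfloor u+s\rfloor,
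\]
together with $\varphi_s(z)=\infty$ when $z=\infty$ or $s=\infty$.
The gluing rule makes $(z,s)\mapsto\varphi_s(z)$ continuous on $T\times[0,\infty)$.
It is continuous at the remaining points because $h(\varphi_s(z))=h(z)+s$.

\begin{proposition}\label{p:ar}
	$X_f$ is an AR of dimension $k+1$.
\end{proposition}
\begin{proof}
	By the countable sum theorem of dimension theory, $\dim X_f=k+1$.
	The flow contracts each $X_{\ge j}$ within itself to $\infty$.
	So $X_f$ is contractible, and it is locally contractible at $\infty$.
	It is locally contractible elsewhere since $T$ is a CW complex.
	A finite dimensional, contractible, locally contractible compactum is an AR \cite[Chapter V]{borsuk}.
\end{proof}

\paragraph{The absolute retract $X(Y)$}
Let $Y$ be a finite simplicial complex of dimension $k\ge1$, with an orientation chosen for each simplex.
Let $K$ be the $k$-skeleton of the cone $a*Y$ on a new vertex $a$.
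For each $k$-simplex $\gs$ of $Y$, attach an oriented $k$-sphere $S_\gs$ to $K$ at the point $a$.
Call the result $W$.
It is a CW complex whose cells are the simplices of $K$ and one $k$-cell for each $S_\gs$.
Put
\[
	B_\gs:=\partial(a*\gs)\cup S_\gs\subset W.
\]
This is a wedge of two $k$-spheres, and $B_\gs\cap Y=\gs$.

Define $f:W\to W$ to be the identity on $K$.
On $S_\gs$ let it be a piecewise linear map $(S_\gs,a)\to(B_\gs,a)$ which has degree $3$ on $S_\gs$ and degree $1$ on $\partial(a*\gs)$.
Such a map exists since $k\ge1$.
Thus, $f(B_\gs)\subset B_\gs$, and on cellular chains
\begin{equation}\label{e:f}
	f_*(\gs)=\gs,\qquad f_*(S_\gs)=3S_\gs+\gs-a*\partial\gs .
\end{equation}
We define $X(Y):=X_f$.

\section{Embedding finite telescopes}

In this section $W$ is a compact $k$-dimensional polyhedron and $f$ is piecewise linear, as is the case for $X(Y)$.

\begin{lemma}\label{l:gp}
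	For any piecewise linear map $g:W\to\rr^{2k+1}$ there is a homotopy $g_u$, $u\in[0,1]$, such that $g_1=g$ and $g_u$ is a piecewise linear embedding for each $u<1$.
\end{lemma}
\begin{proof}
	Triangulate $W$ so that $g$ is linear on simplices.
	Call a simplexwise linear map \emph{generic} if it takes every set of at most $2k+2$ vertices to affinely independent points.
	Generic maps are embeddings.
	Choose a generic map $g'$.
	The map $(1-s)g+sg'$ is generic wherever finitely many polynomials in $s$ are nonzero, namely, certain minors which are nonzero at $s=1$.
	So it is generic for all $s$ in some interval $(0,s_0]$.
	Put $s=(1-u)s_0$.
\end{proof}

\begin{proposition}\label{p:quasi}
	$X_f$ quasi-embeds in $\rr^{2k+2}$.
\end{proposition}
\begin{proof}
	Fix $j\ge1$ and let $g^j_0:W\to\rr^{2k+1}$ be the zero map.
	For $i=j-1,\dots,0$ in turn, apply Lemma~\ref{l:gp} to get a homotopy $g^i_u$ with $g^i_1=g^{i+1}_0\circ f$.
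	Send $[x,u,i]$ to $(g^i_u(x),i+u)$ when $i<j$, and send $X_{\ge j}$ to $(0,j)$.
	This defines a continuous map $X_f\to\rr^{2k+1}\times\rr$.
	Its only fiber with more than one point is $X_{\ge j}$, whose diameter tends to $0$ as $j\to\infty$.
\end{proof}

\section{Odd homology classes}\label{s:odd}

Let $Z$ be a Hausdorff space with a free involution $t$.
Let $\pi:Z\to Z/t$ be the double cover and $w\in H^1(Z/t;\zz/2)$ its Stiefel--Whitney class.
The \emph{transfer}, $\tr$, sends a singular simplex of $Z/t$ to the sum of its two lifts.
It fits into an exact sequence of chain complexes
\begin{equation}\label{e:gysin}
	0\to C_*(Z/t;\zz/2)\xrightarrow{\ \tr\ }C_*(Z;\zz/2)\xrightarrow{\ \pi\ }C_*(Z/t;\zz/2)\to0 .
\end{equation}
The associated long exact sequence is the Gysin sequence of the double cover, and its connecting homomorphism is cap product with $w$.

Call an integral class $\xi\in H_d(Z)$ \emph{odd} if its mod $2$ reduction equals $\tr\bar\xi$ for some $\bar\xi\in H_d(Z/t;\zz/2)$ with $\langle w^d,\bar\xi\rangle=1$.
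Adding twice a class to an odd class gives an odd class.
Since $\tr$ and $w$ are natural, equivariant maps take odd classes to odd classes.
Call $\xi$ \emph{$3$-divisible} if it belongs to $3^jH_d(Z)$ for every $j$.

\begin{lemma}\label{l:criterion}
	Suppose $X$ is a compactum, $d\ge1$, and $H_d(\wt X)$ contains an odd, $3$-divisible class.
	Then $X$ does not embed in $\rr^{d+1}$.
\end{lemma}
\begin{proof}
	The Gauss map of an embedding would take this class to an odd, $3$-divisible class $\eta\in H_d(S^d)=\zz$.
	Divisibility gives $\eta=0$.
	Oddness says that the mod $2$ reduction of $\eta$ is $\tr[\rr P^d]=[S^d]$, which is nonzero.
\end{proof}

The next lemma says that oddness is preserved by suspension.

\begin{lemma}\label{l:suspend}
	Suppose $Z=U\cup tU$, where $U$ is open and the homology of $U$ vanishes in degrees $d$ and $d+1$, with coefficients in both $\zz$ and $\zz/2$.
	Then the Mayer--Vietoris homomorphism $H_{d+1}(Z)\to H_d(U\cap tU)$ is an isomorphism, and its inverse takes odd classes to odd classes.
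\end{lemma}
\begin{proof}
	By exactness, the homomorphism is an isomorphism for both coefficient groups.
	Suppose it takes $\xi$ to an odd class $\eta$.
	From now on, work modulo $2$.
	There is a $d$-cycle $y$ in $(U\cap tU)/t$ such that $\tr y$ represents $\eta$ and $\langle w^d,[y]\rangle=1$.
	Since $H_d(U;\zz/2)=0$, we have $\tr y=\partial x$ for some chain $x$ in $U$.
	Then $\partial\pi x=\pi\tr y=0$, so $\pi x$ is a cycle.
	The Mayer--Vietoris homomorphism takes the class of $\tr\pi x=x+tx$ to $[\partial x]=\eta$.
	Hence, $\xi=\tr[\pi x]$.
	The equation $\partial x=\tr y$ also says that the connecting homomorphism of \eqref{e:gysin} takes $[\pi x]$ to $[y]$.
	Therefore,
	\[
		\langle w^{d+1},[\pi x]\rangle=\langle w^d,w\cap[\pi x]\rangle=\langle w^d,[y]\rangle=1.\qedhere
	\]
\end{proof}

For a finite $k$-dimensional simplicial complex $Y$, let $P(Y)\subset\wt Y$ be the union of the cells $\gs\times\gt$, where $\gs$ and $\gt$ are disjoint closed $k$-simplices.
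The $2k$-cells of $P(Y)/t$ correspond to unordered pairs $\{\gs,\gt\}$.
Given a total order on the vertices of $Y$, such a pair is \emph{meshed} if the vertices of $\gs$ and $\gt$ alternate in that order.
We use the following standard formula (see \cite[Section 3]{ados} and \cite[Appendix D]{mtw}).
For any total order, the class $w^{2k}\in H^{2k}(P(Y)/t;\zz/2)$ is represented by the cellular cocycle
\begin{equation}\label{e:mesh}
	\nu(\{\gs,\gt\})=
	\begin{cases}
		1,&\text{if $\{\gs,\gt\}$ is meshed,}\\
		0,&\text{if not.}
	\end{cases}
\end{equation}

\section{Some lemmas on cycles}

We define two chains and a map, and then prove one or two lemmas about each.

\paragraph{The chain $\gO_M$.}
Suppose $L$ is a finite $k$-dimensional flag complex with $H_k(L)\ne0$, where $k\ge 1$.
Choose a nonzero integral $k$-cycle $M=\sum m_b\,b$.
After dividing by a common factor, we may assume that some $k$-simplex $\gD$ has odd coefficient $m_\gD$.
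Write $\gD^0$ for its vertex set.

For each sign vector $\geps\in\{\pm\}^{\gD^0}$ there is a simplicial section $\iota_\geps:L\to\OL$ of $p$, given by $\iota_\geps(v)=v^{\geps(v)}$ for $v\in\gD^0$ and $\iota_\geps(v)=v^-$ for all other $v$.
Let $D\subset\OL$ be the union of the images of these sections.
In the language of \cite{ados}, $D$ is $L$ doubled over $\gD$.
Writing $\sgn\geps$ for the product of the signs in $\geps$, put
\[
	\gO_M:=\sum_\geps(\sgn\geps)\ \iota_\geps(M)\times\iota_{-\geps}(M)\in C_{2k}(D\times D).
\]
This is a cycle, since each summand is a product of cycles.

\paragraph{The chain $\Theta$.}
Let $Y$ be any finite simplicial complex of dimension $k\ge1$, and let $W$, $f$ and $X=X(Y)$ be as in Section~\ref{s:prelim}.
Define a subcomplex of $W\times W$ by
\[
	N:=\bigcup B_\gs\times\gt,
\]
where $(\gs,\gt)$ ranges over the ordered pairs of disjoint $k$-simplices of $Y$.
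It contains $P(Y)$.
For such a pair, $B_\gs$ and $\gt$ are disjoint and each is mapped into itself by $f$.
Hence,
\begin{equation}\label{e:N}
	N\subset\wt W\qquad\text{and}\qquad(f\times f)(N)\subset N.
\end{equation}
Given an integral $2k$-cycle $\gO=\sum\omega(\gs,\gt)\,\gs\times\gt$ in $P(Y)$, put
\[
	\Theta:=\sum\omega(\gs,\gt)\,S_\gs\times\gt\in C_{2k}(N).
\]

\paragraph{The map $\psi$.}
Let $CW$ be the cone obtained from $W\times[0,\infty]$ by collapsing $W\times\{\infty\}$ to a point $o$.
The flow defines a map $c:CW\to X$ by $c[x,s]=\varphi_s[x,0,0]$.
It satisfies
\begin{equation}\label{e:c}
	h(c[x,s])=s\qquad\text{and}\qquad c[x,s+1]=\theta\bigl(c[f(x),s]\bigr).
\end{equation}
For a subcomplex $A\subset W\times W$, let
\[
	J(A):=\bigl\{([x,s],[y,s'])\in CW\times CW\bigm|(x,y)\in A,\ (s,s')\ne(\infty,\infty)\bigr\}.
\]
Define $\psi:J(N)\to X\times X$ to be the restriction of $c\times c$.

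The space $J(A)$ is covered by the open sets $U=\{s<\infty\}$ and $U'=\{s'<\infty\}$, whose intersection is $A\times[0,\infty)^2$.
Sliding $s'$ to $\infty$ and $s$ to $0$ deformation retracts $U$ onto a copy of the first projection of $A$, which is a subcomplex of $W$.
So the homology of $U$ vanishes above degree $k$, with any coefficients.
The same holds for $U'$.
Since $2k>k$, the Mayer--Vietoris homomorphism has an inverse
\[
	\gS:H_{2k}(A)\xrightarrow{\ \cong\ }H_{2k+1}(J(A)).
\]
It commutes with inclusions of subcomplexes.

\begin{lemma}\label{l:support}
	The cycle $\gO_M$ lies in $P(D)$.
	For $k$-simplices $\gs,\gt$ of $D$, the coefficient of $\gs\times\gt$ in $\gO_M$ is odd if and only if
	\begin{equation}\tag{$*$}
		\gs\cap\gt=\emptyset,\qquad\gD^0\subset p(\gs)\cup p(\gt),\qquad\text{and}\qquad m_{p(\gs)}m_{p(\gt)}\text{ is odd.}
	\end{equation}
\end{lemma}
\begin{proof}
	Fix $k$-simplices $b,b'$ of $L$.
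	The part of $\gO_M$ lying over $b\times b'$ is
	\[
		m_bm_{b'}\sum_\geps(\sgn\geps)\ \iota_\geps(b)\times\iota_{-\geps}(b').
	\]
	If some $v\in\gD^0$ lies in neither $b$ nor $b'$, then changing $\geps(v)$ preserves the cell and reverses its sign.
	So the sum is $0$.

	Suppose $\gD^0\subset b\cup b'$.
	A common vertex of $b$ and $b'$ outside $\gD$ would be adjacent to every vertex of $\gD$.
	This is impossible, since $L$ is flag and has dimension $k$.
	So every common vertex lies in $\gD$, where $\iota_\geps$ and $\iota_{-\geps}$ choose different lifts.
	Thus, $\iota_\geps(b)$ and $\iota_{-\geps}(b')$ are disjoint.

	Conversely, let $\gs,\gt$ be disjoint lifts of $b,b'$ to $D$.
	There is exactly one $\geps$ with $\gs=\iota_\geps(b)$ and $\gt=\iota_{-\geps}(b')$.
	Indeed, $\gs$ determines $\geps$ on $\gD^0\cap b$ and $\gt$ determines it on $\gD^0\cap b'$, and the two prescriptions agree by disjointness.
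	So the coefficient of $\gs\times\gt$ is $\pm m_bm_{b'}$.
\end{proof}

\begin{lemma}\label{l:omegaodd}
	The class of $\gO_M$ in $H_{2k}(P(D))$ is odd.
	Hence, so is its class in $H_{2k}(P(\OL))$.
\end{lemma}
\begin{proof}
	Condition $(*)$ is symmetric in $\gs$ and $\gt$.
	So, modulo $2$, $\gO_M$ is the transfer of the sum $\bar\gO$ of all unordered pairs which satisfy $(*)$.
	Since the transfer is an injective chain map, $\bar\gO$ is a cycle.
	It is the cycle which \cite[Section 4]{ados} associates to the mod $2$ reduction of $M$, and it is shown there that $\nu(\bar\gO)=1$.
	For completeness we include a direct count.

	Order the vertices of $D$ so that $v^+$ immediately follows $v^-$ for each $v\in\gD^0$.
	A pair $\{\gs,\gt\}$ in $\bar\gO$ uses at least one lift of each $v\in\gD^0$.
	If it uses only one lift of some such $v$, take the first $v$ for which this happens and replace that lift by the other one.
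	This operation is a fixed point free involution on these pairs, and it does not affect meshing.
	So these pairs contribute $0$ to $\nu(\bar\gO)$.

	Each remaining pair has as its vertices precisely the $2k+2$ lifts of the vertices of $\gD$.
	Exactly one of these pairs is meshed, namely, the one in which one simplex has all signs $-$ and the other has all signs $+$.
	It satisfies $(*)$ because $m_\gD$ is odd.
	By \eqref{e:mesh}, $\langle w^{2k},[\bar\gO]\rangle=1$.
\end{proof}

\begin{lemma}\label{l:eigen}
	For any $2k$-cycle $\gO$ in $P(Y)$, the chain $\Theta$ is a cycle and
	\[
		(f\times f)_*(\gO+2\Theta)=3(\gO+2\Theta).
	\]
\end{lemma}
\begin{proof}
	The components of $\partial\gO$ in bidegrees $(k-1,k)$ and $(k,k-1)$ vanish separately.
	That is,
	\[
		\sum_\gs\omega(\gs,\gt)\,\partial\gs=0\ \text{ for each }\gt,
		\qquad
		\sum_\gt\omega(\gs,\gt)\,\partial\gt=0\ \text{ for each }\gs.
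	\]
	Since $\partial S_\gs=0$, the second equation gives $\partial\Theta=0$.
	By \eqref{e:f}, $(f\times f)_*\gO=\gO$ and
	\[
		(f\times f)_*\Theta=3\Theta+\gO-\sum\omega(\gs,\gt)\,(a*\partial\gs)\times\gt .
	\]
	The last sum vanishes by the first equation.
	So $\gO+2\Theta$ is sent to $\gO+6\Theta+2\gO$.
\end{proof}

\begin{lemma}\label{l:psi}
	The image of $\psi$ lies in $\wt X$.
	For each $\alpha\in H_{2k}(N)$,
	\[
		\psi_*\gS\alpha=(\theta\times\theta)_*\,\psi_*\gS\,(f\times f)_*\alpha\qquad\text{in }H_{2k+1}(\wt X).
	\]
\end{lemma}
\begin{proof}
	Suppose $c[x,s]=c[y,s']$, where $(x,y)\in N$ and $(s,s')\ne(\infty,\infty)$.
	Comparing heights gives $s=s'<\infty$.
	Then $f^j(x)=f^j(y)$ for $j=\lfloor s\rfloor$, contrary to \eqref{e:N}.
	This proves the first statement.

	Since $\theta$ is injective, $\theta\times\theta$ maps $\wt X$ to itself.
	Define self-maps $F$ and $R_u$ of $J(N)$, for $u\in[0,1]$, by
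	\begin{align*}
		F([x,s],[y,s'])&=([f(x),s],[f(y),s']),\\
		R_u([x,s],[y,s'])&=([x,s+u],[y,s'+u]).
	\end{align*}
	By \eqref{e:c}, $\psi\circ R_1=(\theta\times\theta)\circ\psi\circ F$.
	So $\psi\circ R_u$ is a homotopy in $\wt X$ from $\psi$ to $(\theta\times\theta)\circ\psi\circ F$.
	Finally, $F$ preserves $U$ and $U'$, and on $U\cap U'=N\times[0,\infty)^2$ it is the product of $f\times f$ with the identity.
	By naturality of the Mayer--Vietoris sequence, $F_*\gS=\gS\,(f\times f)_*$.
\end{proof}

\section{Proof of the Main Theorem}

By Proposition~\ref{p:ar}, $X(\OL)$ is an AR of dimension $k+1$, and Proposition~\ref{p:quasi} gives statement (2).
We prove statement (1) for a larger class of complexes.

\subsection{The case of Euclidean space}

\begin{theorem}\label{t:class}
	Suppose $Y$ is a finite simplicial complex of dimension $k\ge1$ such that $H_{2k}(P(Y))$ contains an odd class, and let $X=X(Y)$.
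	Then $H_{2k+1}(\wt X)$ contains an odd, $3$-divisible class.
	Consequently, $X$ does not embed in $\rr^{2k+2}$.
\end{theorem}
\begin{proof}
	Let $\gO$ be a cellular cycle representing an odd class, and put
	\[
		\xi:=\psi_*\gS[\gO+2\Theta]\in H_{2k+1}(\wt X).
	\]
	By Lemmas~\ref{l:eigen} and~\ref{l:psi}, $\xi=3(\theta\times\theta)_*\xi$.
	Iterating, $\xi=3^j(\theta\times\theta)^j_*\xi$ for all $j$.
	So $\xi$ is $3$-divisible.

	Switching the factors of $CW\times CW$ is a free involution on $J(P(Y))$.
	It interchanges $U$ and $U'$, and the inclusion of $P(Y)$ into $U\cap U'$ at $s=s'=0$ is equivariant.
	By Lemma~\ref{l:suspend}, $\gS[\gO]$ is an odd class of $J(P(Y))$.
	The restriction of $\psi$ to $J(P(Y))$ is equivariant, so $\psi_*\gS[\gO]$ is odd.
	It differs from $\xi$ by $2\psi_*\gS[\Theta]$.
	So $\xi$ is odd.
	The last statement follows from Lemma~\ref{l:criterion}.
\end{proof}

\subsection{The case of products and manifolds}

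\begin{theorem}\label{t:product}
	Let $X$ be as in Theorem~\ref{t:class} and let $r\ge0$.
	Then $X\times[-1,1]^r$ does not embed in any topological manifold of dimension $2k+2+r$.
\end{theorem}
\begin{proof}
	Suppose $Q$ is a contractible compactum and $H_d(\wt Q)$ contains an odd, $3$-divisible class, where $d\ge1$.
	Let $Z$ be the suspension of $\wt Q$, with coordinates $(x,y,u)$ for $u\in[-1,1]$ and with the free involution $(x,y,u)\mapsto(y,x,-u)$.
	Lemma~\ref{l:suspend}, applied to the contractible open set $\{u>-1\}$, gives an odd, $3$-divisible class in $H_{d+1}(Z)$.
	Choose a homotopy $\kappa_u:Q\to Q$ with $\kappa_0$ the identity and $\kappa_1$ constant.
	Then
	\[
		(x,y,u)\mapsto\bigl((\kappa_{|u|}(x),u),\ (\kappa_{|u|}(y),-u)\bigr)
	\]
	is an equivariant map from $Z$ to the deleted product of $Q\times[-1,1]$.
	So that deleted product has an odd, $3$-divisible class in degree $d+1$.
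	Starting from Theorem~\ref{t:class} and applying this $r$ times, we see from Lemma~\ref{l:criterion} that $X\times[-1,1]^r$ does not embed in $\rr^{2k+2+r}$.

	An embedding in a manifold would take $X_{\ge j}\times[-\delta,\delta]^r$ into a single chart, for large $j$ and small $\delta>0$.
	Since this set is homeomorphic to $X\times[-1,1]^r$, the theorem follows.
\end{proof}

If $L$ is flag and $H_k(L)\ne0$, then by Lemma~\ref{l:omegaodd} these theorems apply to $Y=\OL$.
This completes the proof of the Main Theorem.

\begin{example}\label{ex:k33}
	The theorems also apply to $Y=D$.
	When $L$ is the boundary of the $(k+1)$-dimensional cross-polytope, $D$ is van Kampen's complex, the join of $k+1$ three-point sets.
	This case already answers Borsuk's Problem.

	For $k=1$ we have $D=K_{3,3}$, and $W$ is the graph $K_{3,3,1}$ with nine loops attached at its apex, one for each edge $\gs$ of $K_{3,3}$.
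	The map $f$ fixes $K_{3,3,1}$.
	It sends the loop $S_\gs$ three times around itself and then once around the triangle over $\gs$.
	The compactified telescope of this map is a $2$-dimensional AR which does not embed in any $4$-manifold.
\end{example}

\begin{remark}
	For $k=1$ the proof can be pictured as follows.
	Imagine the AR of Example~\ref{ex:k33} embedded in $\rr^4$.
	Under the flow, the triangle over $\gs$ and the $4$-cycle of $K_{3,3}$ disjoint from $\gs$ sweep out disks which meet only at $\infty$.
	The sum $\ell$ of the nine resulting intersection numbers is odd, as in the intrinsic linking theorems of Sachs \cite{sachs} and Conway--Gordon \cite{cg}.
	Let $x_i$ be the corresponding sum with the triangles replaced by the loops at height $i$.
	Then $x_i=3x_{i+1}+\ell$.
	Finitely many of these equations can always be solved in integers, which reflects statement (2) of the Main Theorem.
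	Together they force the odd number $2x_0+\ell=3^i(2x_i+\ell)$ to be divisible by every power of $3$.
\end{remark}

\section{Absolute retracts with no embeddable open sets}

We use the following criterion of Hanner \cite{hanner}.
A compactum $Z$ is an ANR if, for each $\delta>0$, its identity map is homotopic to a map which factors through an ANR, by a homotopy whose tracks have diameter $<\delta$.
We also use the facts that a contractible ANR is an AR and that a one-point union of two ARs is an AR \cite{borsuk}.

\begin{theorem}\label{t:nowhere}
	For each $n\ge2$ there is an $n$-dimensional AR in which no nonempty open subset embeds in $\rr^{2n}$.
\end{theorem}
\begin{proof}
	Let $X$ be an $n$-dimensional AR as in statement (1) of the Main Theorem.
	Put $Z_0=X$.
	Form $Z_{i+1}$ from $Z_i$ by attaching a new copy of $X$, identifying its point $\infty$ with a point $z_i\in Z_i$.
	By a diagonal enumeration of countable dense sets, choose the $z_i$ so that $\{z_i\mid i\ge j\}\cap Z_j$ is dense in $Z_j$ for each $j$.
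	Each $Z_i$ is an $n$-dimensional AR.
	Collapsing the new copy of $X$ is a retraction $Z_{i+1}\to Z_i$.
	Let $Z$ be the inverse limit of these retractions.
	It is an $n$-dimensional compactum which contains each $Z_i$.
	The projections $q_i:Z\to Z_i$ are retractions, and the diameters of their fibers tend uniformly to $0$.

	The flow on the new copy of $X$ in $Z_{i+1}$ gives a homotopy $H_s:Z\to Z$, $s\in[i,i+1]$, from $q_i$ to $q_{i+1}$, with $q_i\circ H_s=q_i$.
	Concatenate these homotopies and let $H_\infty$ be the identity.
	Then $q_j\circ H_s=q_j$ for all $s\ge j$.
	It follows that $H$ is continuous on $Z\times[0,\infty]$, and that its restriction to $[j,\infty]$ is a homotopy from $q_j$ to the identity whose tracks lie in fibers of $q_j$.
	By Hanner's criterion, $Z$ is an ANR.
	Taking $j=0$ shows that $Z$ is contractible.
	So $Z$ is an AR.

	Any nonempty open subset of $Z$ contains $q_j^{-1}(V)$ for some $j$ and some nonempty open set $V\subset Z_j$.
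	Choose $i\ge j$ with $z_i\in V$.
	The copy of $X$ attached at $z_i$ lies in $q_j^{-1}(V)$, and it does not embed in $\rr^{2n}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ados}
G.~Avramidi, M.~W.~Davis, B.~Okun and K.~Schreve,
\emph{The action dimension of right-angled Artin groups},
Bull. Lond. Math. Soc. \textbf{48} (2016), 115--126.

\bibitem{borsuk}
K.~Borsuk,
\emph{Theory of Retracts},
Monografie Matematyczne 44, PWN, Warsaw, 1967.

\bibitem{cg}
J.~H.~Conway and C.~McA.~Gordon,
\emph{Knots and links in spatial graphs},
J. Graph Theory \textbf{7} (1983), 445--453.

\bibitem{hanner}
O.~Hanner,
\emph{Some theorems on absolute neighborhood retracts},
Ark. Mat. \textbf{1} (1951), 389--408.

\bibitem{vk}
E.~R.~van Kampen,
\emph{Komplexe in euklidischen R\"aumen},
Abh. Math. Sem. Univ. Hamburg \textbf{9} (1933), 72--78, 152--153.

\bibitem{mtw}
J.~Matou\v{s}ek, M.~Tancer and U.~Wagner,
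\emph{Hardness of embedding simplicial complexes in $\rr^d$},
J. Eur. Math. Soc. \textbf{13} (2011), 259--295.

\bibitem{m09}
S.~A.~Melikhov,
\emph{The van Kampen obstruction and its relatives},
Proc. Steklov Inst. Math. \textbf{266} (2009), 142--176.

\bibitem{ms}
S.~A.~Melikhov and E.~V.~Shchepin,
\emph{The telescope approach to embeddability of compacta},
arXiv:math/0612085.

\bibitem{mz}
S.~A.~Melikhov and J.~Zaj\k{a}c,
\emph{Contractible polyhedra in products of trees and absolute retracts in products of dendrites},
Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem{sachs}
H.~Sachs,
\emph{On a spatial analogue of Kuratowski's theorem on planar graphs --- an open problem},
Graph Theory (\L ag\'ow, 1981), Lecture Notes in Math. 1018, Springer, 1983, 230--241.

\end{thebibliography}

\end{document}
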